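\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Age}{\operatorname{Age}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\ind}{\mathrel{\downarrow}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Simple homogeneous Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C45, 03C66, 46B04}
\keywords{simplicity, homogeneous models, Lebesgue spaces,
Fra\"{\i}ss\'e Banach spaces}

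\begin{abstract}
Call a large real Banach space \emph{homogeneous} if linear
isometries between small subspaces extend to isometries of the whole
space and its finite-dimensional subspaces form a closed class.
Buechler and Lessmann developed simplicity theory for homogeneous
structures and showed that it applies to Hilbert spaces. We find all
the homogeneous Banach spaces to which it applies. They are the
$L_p$-spaces with $1\le p<\infty$ and $p\ne4,6,8,\dots$. It follows
that a Banach space whose theory is simple and eliminates quantifiers
is elementarily equivalent to some $L_p[0,1]$, and that a separable
Fra\"{\i}ss\'e Banach space which is stable in the sense of Krivine
and Maurey is isometric to some $L_p[0,1]$. This proves the stable
case of the conjectured classification of Fra\"{\i}ss\'e Banach
spaces. We also prove that conjecture for reflexive spaces whose
isometry group is extremely amenable.
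\end{abstract}

\maketitle

The purpose of this paper is to show that two abstract conditions,
homogeneity and simplicity, characterize the Lebesgue spaces among
Banach spaces. Neither condition mentions a measure, a lattice order
or an exponent. We begin by explaining where the question comes from,
since it has one root in model theory and another in functional
analysis. The few facts from model theory used in the proof are
listed in Section~\ref{sec:prelim}, and a reader who accepts them
needs no further logic.

The characteristic theorems of geometrical stability theory recognize
a classical object from the behavior of an independence relation. An
early example is the theorem of Cherlin, Mills and Zil'ber that a
countably categorical strictly minimal set is a pure set or an affine
or projective geometry over a finite field (see \cite{CHL}). Buechler
and Lessmann \cite{BL} set out to make such methods available beyond
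first-order logic, with functional analysis as an intended
application. They showed that dividing gives a good independence
relation in every \emph{simple} homogeneous structure. Their main
example is a Hilbert space, homogeneous for its quantifier-free
relations, in which independence is orthogonality. Which other Banach
spaces are examples, and is any of them simple without being stable?

We answer both questions for spaces whose finite-dimensional
subspaces form a closed class, which is the usual form of compactness
for Banach spaces. \emph{A homogeneous Banach space is simple if and
only if it is an $L_p$-space with $1\le p<\infty$ and
$p\ne4,6,8,\dots$} (Theorems~\ref{thm:main} and~\ref{thm:equiv}). In
particular, all the examples are stable.

In analysis, the classification of homogeneous Banach spaces is a
multidimensional relative of Mazur's rotation problem; see the survey
\cite{CFR}. Using the equimeasurability theorem of Plotkin and Rudin,
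Lusky \cite{Lu} proved that $L_p[0,1]$ is approximately
ultrahomogeneous for $p\ne4,6,8,\dots$. Randrianantoanina \cite{Ra}
showed how badly this fails for the excluded exponents. Ferenczi,
Lopez-Abad, Mbombo and Todorcevic \cite{FLMT} introduced
\emph{Fra\"{\i}ss\'e} Banach spaces, proved that Lusky's spaces are
Fra\"{\i}ss\'e, and asked whether these and the Gurarij space are the
only separable ones. Ferenczi and Lopez-Abad \cite{FL} studied this
conjecture by means of isometric envelopes and obtained a
characterization of Hilbert space. As far as we know, the conjecture
has been open even for spaces that are stable in the sense of Krivine
and Maurey \cite{KM}. Corollary~\ref{cor:fraisse} proves it for those
spaces. Corollary~\ref{cor:ramsey} proves it for reflexive spaces
with an extremely amenable isometry group. We do not settle the
conjecture in general.

Earlier theorems locate a classical space \emph{inside} a stable one.
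Krivine and Maurey find almost isometric copies of some $\ell_p$, and
Shelah and Usvyatsov \cite{SU} find a Hilbert space spanned by a
Morley sequence. Here the whole space must be identified, and this
takes three steps. First we find an exponent $p$ such that
independent subspaces form an $\ell_p$-sum. Next we show that
\[
\|x+a+b\|^p+\|x\|^p=\|x+a\|^p+\|x+b\|^p
\]
whenever $a$ and $b$ span an $\ell_p$-sum, however $x$ depends on
them. Finally we average an arbitrary finite-dimensional subspace
over the orthogonal group. The result is a Euclidean space, which
lies in a copy of $L_p$, and the identity forces the pieces of the
average to embed in $L_p$ as well.

Several ideas are borrowed. The exponent comes from Krivine's theorem
\cite{Kr}. The substitution argument in Section~\ref{sec:sum} is in
the tradition of Bohnenblust \cite{Bo} and Zippin \cite{Zi}.
Lemma~\ref{lem:resample} is close in spirit to the proofs that
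randomizations of unstable theories \cite{BY3} and Hilbert spaces
with a generic predicate \cite{BHV} are not simple. The definable
closures in Section~\ref{sec:reflexive} are a version of the
envelopes of \cite{FL}.

\section{Banach spaces as logical structures}
\label{sec:prelim}

\subsection{Homogeneous Banach spaces}

All normed spaces are real. An \emph{embedding} is a linear isometry
and an \emph{automorphism} is a surjective one. The \emph{age} of a
normed space $V$, written $\Age(V)$, is the class of
finite-dimensional spaces that embed in $V$. A class of
finite-dimensional spaces is \emph{closed} if it contains $(\R^n,N)$
whenever the norm $N$ is a pointwise limit of norms from the class.

We write $L_p$ for $L_p[0,1]$. Recall that $\Age(L_p)$ is the closure
of the class of subspaces of the spaces $\ell_p^n$. It contains the
age of every $L_p(\mu)$, and it contains every Euclidean space.

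Fix a cardinal $\lambda$ much larger than the other cardinals that
occur below. \emph{Small} means of cardinality less than $\lambda$.

\begin{definition}
An infinite-dimensional Banach space $X$ is \emph{homogeneous} if
\begin{enumerate}[(1)]
\item $\Age(X)$ is closed;
\item every embedding of a small subspace of $X$ into $X$ extends to
an automorphism of $X$;
\item every small normed space $V$ with $\Age(V)\subset\Age(X)$
embeds in $X$.
\end{enumerate}
\end{definition}

Equip $X$ with the finite unions and intersections of the relations
$\|\sum r_iv_i\|\le r$ and $\|\sum r_iv_i\|\ge r$. It is then a
strongly $\lambda$-homogeneous logical structure in the sense of
\cite{BL}. The type of a tuple records the norms of its linear
combinations. In particular, all unit vectors have the same type.

\begin{remark}\label{rem:homog}
(i) The ages of homogeneous Banach spaces are exactly the closed
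classes that contain spaces of every dimension, are closed under
subspaces, and have the amalgamation property. Indeed, ultraproducts
extend amalgamation to infinite-dimensional spaces with age in the
class, and the usual construction of a homogeneous universal model
applies.

(ii) Suppose that $V$ is small, $\Age(V)\subset\Age(X)$, and a
subspace $E$ of $V$ has been identified with a subspace of $X$. By
(2) and (3) we may assume that $E\subset V\subset X$. We do this
without comment.

(iii) Given a sequence of small tuples from $X$ with a common index
set, bounded in each coordinate, the limit of their types along an
ultrafilter is realized in $X$. This follows by applying (1) and (3)
to an ultraproduct. We refer to it as \emph{compactness}.
\end{remark}

\subsection{Dividing and simplicity}

A partial type $\pi(v,\bar b)$ \emph{divides} over $C$ if there is an
infinite $C$-indiscernible sequence $(\bar b_j)$ in $\tp(\bar b/C)$
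such that $\bigcup_j\pi(v,\bar b_j)$ is not realized in $X$. We write
$A\ind_CB$ if $\tp(\bar a/\bar b)$ does not divide over $C$ for any
finite $\bar a$ from $A$ and $\bar b$ from $B\cup C$. We omit $C$
when it is empty. The relation is unchanged when $A$ and $B$ are
replaced by their linear spans, and it is preserved when elements of
$B$ are added to $C$. A family is \emph{independent} if $a\ind B$
whenever $a$ is one of its members and $B$ consists of the others.

The space $X$ is \emph{simple} if, for some infinite $\kappa$, it is
$\kappa$-simple in the sense of \cite[Definition 2.5]{BL}. Apart from
finite character, which here follows from compactness, the definition
amounts to the first two of the following properties.

\begin{proposition}[Buechler--Lessmann]\label{prop:facts}
Let $X$ be a $\kappa$-simple homogeneous Banach space.
\begin{enumerate}[\rm(S1)]
\item For every finite $\bar a$ and every set $A$ there is
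$B\subset A$ with $|B|<\kappa$ and $\bar a\ind_BA$.
\item For every finite $\bar a$ and all sets $B,C$ there is a
realization $\bar a'$ of $\tp(\bar a/C)$ with $\bar a'\ind_CB$.
\item The relation $\ind$ is symmetric and transitive.
\item There is an infinite independent indiscernible sequence $I$ of
distinct unit vectors with the following property. If $b$ is a unit
vector and some $a'$ satisfies $\tp(a'b')=\tp(ab)$ for all $b'\in I$,
then $a\ind b$.
\item Let $|C|<\kappa$ and let $(\bar b_j)_{j<\omega}$ be
$C$-indiscernible. If $\pi(v,\bar b_0)$ does not divide over $C$,
then neither does $\pi(v,\bar b_0)\cup\pi(v,\bar b_1)$.
\end{enumerate}
\end{proposition}

In \cite{BL}, (S1) and (S2) are Definition 2.5 together with Lemma
2.6, (S3) is Theorem 2.14 and Corollary 2.15, and (S5) is Lemma 3.11.
Property (S4) is Lemma 2.4 and Proposition 2.5, applied to a Morley
sequence of unit vectors indexed by $\kappa^+$ in reverse order. Those
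results require the type of a unit vector to be large. It is, because
Ramsey's theorem and compactness give an infinite indiscernible
sequence of distinct unit vectors. As usual, (S3) implies that
disjoint subfamilies of an independent family are independent from
each other.

\section{The norm of an independent sum}
\label{sec:sum}

In this section $X$ is a $\kappa$-simple homogeneous Banach space.
Our goal is the following analogue of the theorem of Pythagoras.

\begin{theorem}\label{thm:sum}
There is $p\in[1,\infty)$ such that $\|a+b\|^p=\|a\|^p+\|b\|^p$
whenever $a\ind b$.
\end{theorem}

\subsection{Resampling}

In a simple structure a type can have many free extensions, so it is
not clear at the outset that $\|a+b\|$ is determined by $\|a\|$ and
$\|b\|$. The next lemma takes the place of stationarity. It is used
again in Section~\ref{sec:lebesgue}.

\begin{lemma}[Resampling Lemma]\label{lem:resample}
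Let $1\le p<\infty$, let $\Omega$ be a probability space and $V$ a
normed space, and suppose that
$V\oplus_pL_p(\Omega\times[0,1])\subset X$. For $S\subset[0,1]$ let
$1_S$ be the indicator function of $\Omega\times S$. Let
$C\subset V\oplus_pL_p(\Omega)$ with $|C|<\kappa$, and let
$c\in C\cup\{0\}$. If $S$ has measure $1/2$ and
$x\ind_C\{1_S,1_{S^c}\}$, then
\[
\|x+c+1_S\|=\|x+c+1_{S^c}\|.
\]
\end{lemma}

\begin{proof}
Call the two norms $\alpha$ and $\beta$. For $R,R'\subset[0,1]$ of
measure $1/2$, let $\pi(v;R,R')$ be the partial type
\[
\|v+c+1_R\|=\alpha,\qquad \|v+c+1_{R'}\|=\beta .
\]
By hypothesis $\pi(v;S,S^c)$ does not divide over $C$.

Suppose that $\pi(v;R,R')$ does not divide over $C$ and that the
symmetric difference $Q=R\mathbin{\triangle}R'$ has measure $d>0$.
Choose sets $T_j\subset Q$, for $j<\omega$, which are stochastically
independent and of probability $1/2$ for the normalized measure on
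$Q$, with $T_0=R\setminus R'$. Put
\[
R_j=(R\cap R')\cup T_j,\qquad R'_j=(R\cap R')\cup(Q\setminus T_j).
\]
The type over $C$ of a tuple of functions on $[0,1]$ depends only on
their joint distribution. So the sequence $(1_{R_j},1_{R'_j})$ is
$C$-indiscernible. By (S5), $\pi(v;R_0,R'_0)\cup\pi(v;R_1,R'_1)$ does
not divide over $C$, and hence neither does $\pi(v;R_0,R'_1)$. The
sets $R_0$ and $R_1'$ have measure $1/2$, and their symmetric
difference has measure $d/2$.

By induction, for every $k$ there are $R,R'$ with
$\|1_R-1_{R'}\|=2^{-k/p}$ such that $\pi(v;R,R')$ is realized. The
triangle inequality gives $|\alpha-\beta|\le2^{-k/p}$.
\end{proof}

\subsection{The exponent}

We use Krivine's theorem \cite{Kr} in the following form. If a
sequence in a normed space has infinite-dimensional span, then there
is $p\in[1,\infty]$ such that, for all $n$ and $\eps>0$, some $n$ unit
vectors which are linear combinations of pairwise disjoint finite
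parts of the sequence are $(1+\eps)$-equivalent to the basis of
$\ell_p^n$.

\begin{lemma}\label{lem:noinfty}
For some $n$, $\ell_\infty^n\notin\Age(X)$.
\end{lemma}

\begin{proof}
Otherwise $\Age(X)$ contains every finite-dimensional space, so we
may assume that $\ell_\infty(\kappa\times\{\pm1\}^\omega)\subset X$.
For $i<\kappa$ and $j<\omega$, let $u_{ij}$ take the value
$2\eta_j$ at $(i,\eta)$ and vanish at $(k,\eta)$ for $k\ne i$. Let
$x(i,\eta)=\eta_0$ for all $i$. Then $\|x-u_{i0}\|=1$ and
$\|u_{i0}-u_{i1}\|=4$. The sequence $(u_{ij})_{j<\omega}$ is
indiscernible over $\{u_{k0}:k\ne i\}$, so $\tp(x/u_{i0})$ divides
over every subset of that set. This contradicts (S1) for
$A=\{u_{i0}:i<\kappa\}$.
\end{proof}

\begin{lemma}\label{lem:closed}
Let $a_n,b_n$ be unit vectors with $a_n\ind b_n$. If $\tp(a_nb_n)$
converges to $\tp(ab)$, then $a\ind b$.
\end{lemma}

\begin{proof}
Let $I$ be as in (S4). As $\tp(a_n/b_n)$ does not divide, there is
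$a'_n$ with $\tp(a'_nb')=\tp(a_nb_n)$ for all $b'\in I$. By
compactness and homogeneity there is $a'$ with $\tp(a'b')=\tp(ab)$
for all $b'\in I$. Now apply (S4).
\end{proof}

Apply Krivine's theorem to a countably infinite part of $I$, and fix
the resulting exponent $p$. Since $\Age(X)$ is closed, it contains
every $\ell_p^n$. Hence $p<\infty$ by Lemma~\ref{lem:noinfty}, and
$\Age(L_p)\subset\Age(X)$.

\begin{definition}
Vectors $a,b$ are \emph{partners} if $\|sa+tb\|^p=|s|^p+|t|^p$ for
all $s,t\in\R$.
\end{definition}

The type of a pair of partners is a limit of types of disjointly
supported unit vectors in the span of $I$. So partners are
independent, by Lemma~\ref{lem:closed}. It follows from (S2) and (S3)
that for every set $A$, each unit vector $a$ has a partner $z$ with
$z\ind A\cup\{a\}$.

\begin{lemma}\label{lem:partners}
\leavevmode
\begin{enumerate}[\rm(i)]
\item If $a,b$ are partners and $x\ind\{a,b\}$, then
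$\|x+a\|=\|x+b\|$.
\item If $x\ind y$, then $\|x+y\|=\|x-y\|$.
\item If $(x_i)_{i<\omega}$ is an indiscernible sequence of unit
vectors and $x_0\ind x_1$, then $x_0,x_1$ are partners.
\item For every $\eps>0$ there is $K$ such that among any $K$
independent unit vectors there are two, $x$ and $x'$, with
$\bigl|\,\|x+x'\|-2^{1/p}\bigr|<\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There is a copy of $L_p$ in $X$ in which $2^{-1/p}a$ and
$2^{-1/p}b$ are the indicator functions of the two halves of $[0,1]$.
Apply Lemma~\ref{lem:resample} to $2^{-1/p}x$ with $C=\emptyset$.

(ii) We may assume that $\|y\|=1$. Choose a partner $z$ of $y$ with
$z\ind\{x,y\}$. Then $x\ind\{y,z\}$, and $z$ is also a partner of
$-y$. By (i), both norms equal $\|x+z\|$.

(iii) The type of a partner of $x_0$ over $x_0$ does not divide, so
$x_0$ and $x_1$ have a common partner $w$. Choose a partner $z$ of
$x_0$ with $z\ind\{x_0,x_1,w\}$. By (i),
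\[
\|tz+x_0\|=\|tz+w\|=\|tz+x_1\|\qquad(t\in\R),
\]
so $z$ is a partner of $x_1$. Since $x_0\ind\{x_1,z\}$, another use
of (i) gives $\|tx_0+x_1\|=\|tx_0+z\|$ for all $t$.

(iv) Suppose there is no such $K$. Ramsey's theorem and compactness
give an indiscernible sequence $(x_i)$ such that $\tp(x_0x_1)$ is a
limit of types of independent unit vectors violating the inequality.
Then $x_0,x_1$ are not partners, although $x_0\ind x_1$ by
Lemma~\ref{lem:closed}. This contradicts (iii).
\end{proof}

\subsection{Growth of independent sums}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Let $L(N)$ and $U(N)$ be the infimum and the supremum of
$\|x_1+\dots+x_N\|$ over independent unit vectors $x_1,\dots,x_N$. By
Lemma~\ref{lem:partners}(ii) and convexity, $\|\sum t_ix_i\|$ is a
nondecreasing function of each $|t_i|$. Therefore $L$ and $U$ are
nondecreasing, and a sum of $N$ independent vectors with norms in
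$[r,s]$ has norm in $[rL(N),sU(N)]$.

Let $0<\eps<1$ and take $K$ from Lemma~\ref{lem:partners}(iv). From
$2N+K$ independent unit vectors we can remove, one after another, $N$
pairs whose sums have norm within $\eps$ of $2^{1/p}$. These sums are
independent, and $K$ vectors remain. Thus
\[
(2^{1/p}-\eps)L(N)\le L(2N+K)\le U(2N+K)\le(2^{1/p}+\eps)U(N)+K .
\]
Iterating, and then letting $\eps$ tend to $0$, we obtain
\begin{equation}\label{eq:growth}
\lim_{N\to\infty}\frac{\log L(N)}{\log N}
=\lim_{N\to\infty}\frac{\log U(N)}{\log N}=\frac1p .
\end{equation}

\begin{claim}
Suppose that $y_1,\dots,y_N$ are independent and that $y_j$ is a sum
of $n_j$ independent unit vectors. Then $\sum y_j$ is a sum of
$\sum n_j$ independent unit vectors.
\end{claim}

Let $\bar x_j$ be the given tuple with sum $y_j$. By (S2) we may
replace $\bar x_1,\dots,\bar x_N$ in turn, keeping the type of
$\bar x_j$ over $y_j$, so that
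\[
\bar x_j\ind_{y_j}\bar x_1\dots\bar x_{j-1}\,y_{j+1}\dots y_N .
\]
By (S3) and induction on $j$, the family
$(\bar x_1,\dots,\bar x_j,y_{j+1},\dots,y_N)$ is independent. Each
$\bar x_j$ is itself independent, so the claim follows.

Now let $x_1,\dots,x_n$ be independent unit vectors, $n\ge2$, and put
$\sigma=\|\sum x_i\|$. By homogeneity every vector of norm $\sigma$ is
a sum of $n$ independent unit vectors. By the claim and induction,
every vector of norm $\sigma^k$ is a sum of $n^k$ independent unit
vectors. Hence $L(n^k)\le\sigma^k\le U(n^k)$, and \eqref{eq:growth}
gives $\sigma=n^{1/p}$.

Suppose finally that $a\ind b$. If $\|a\|^p=m$ and $\|b\|^p=n$ are
positive integers, then $a$ and $b$ are sums of $m$ and $n$
independent unit vectors. By the claim, $\|a+b\|^p=m+n$. Multiples of
$a$ and $b$ remain independent, so the general case follows by
scaling and continuity.
\end{proof}

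\begin{corollary}\label{cor:sums}
If $E,F\in\Age(X)$, then $E\oplus_pF\in\Age(X)$.
\end{corollary}

\begin{proof}
By (S2), $X$ contains independent copies of $E$ and $F$.
\end{proof}

\section{Additivity and Lebesgue spaces}
\label{sec:lebesgue}

This section contains the proof of the main theorem.

\begin{theorem}[Classification]\label{thm:main}
Let $X$ be a simple homogeneous Banach space. There is
$p\in[1,\infty)\setminus\{4,6,8,\dots\}$ such that
$\Age(X)=\Age(L_p)$, and $X$ is isometric to $L_p(\mu)$ for some
measure $\mu$.
\end{theorem}

Throughout the section $1\le p<\infty$, and $X$ is a homogeneous
Banach space whose age is closed under $\oplus_p$. Simplicity is
assumed only where stated. Since simple functions are dense and
$\Age(X)$ is closed, the Bochner space $L_p(\Omega;E)$ has age
contained in $\Age(X)$ for every $E\in\Age(X)$.

\begin{notation}
Put $\Phi(x)=\|x\|^p$. Write $a\perp b$ if
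$\Phi(sa+tb)=\Phi(sa)+\Phi(tb)$ for all $s,t\in\R$. For a function
$\Psi$ on a vector space, let $\Delta_u\Psi(x)=\Psi(x+u)-\Psi(x)$.
These operators commute, and
$\Delta_{u+v}=\Delta_u+\Delta_v+\Delta_u\Delta_v$.
\end{notation}

\subsection{Additivity}

\begin{definition}
$X$ is \emph{additive} if $\Delta_a\Delta_b\Phi$ vanishes on all of
$X$ whenever $a\perp b$.
\end{definition}

\begin{proposition}\label{prop:additive}
If $X$ is simple, then $X$ is additive.
\end{proposition}

\begin{proof}
Let $X$ be $\kappa$-simple, let $a\perp b$ and let $x\in X$. We may
assume that $a\ne0$ and $\|b\|=1$. Let $E$ be the span of $x,a,b$,
and identify $L_p([0,1]^\kappa;E)$ with a subspace of $X$. Let
$\hat x$ be the constant function with value $x$. For $i<\kappa$ let
$S_i=\{\omega:\omega_i<1/2\}$, and put
\[
A=\{\,1_{S_i}a,\ 1_{S_i}b,\ 1_{S_i^c}b:\ i<\kappa\,\}.
\]
By (S1) there is $B\subset A$ with $|B|<\kappa$ and
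$\hat x\ind_BA$. Choose an index $i$ that does not occur in $B$, and
let $C=B\cup\{1_{S_i}a\}$. Then
$\hat x\ind_C\{1_{S_i}b,1_{S_i^c}b\}$.

Let $V$ consist of the functions with values in $\R a$. The functions
with values in $\R b$ form a copy of $L_p(\Omega\times[0,1])$, where
$[0,1]$ is the $i$th factor and $\Omega$ is the product of the
others. Since $a\perp b$, these two subspaces form an $\ell_p$-sum.
Moreover $C\subset V\oplus_pL_p(\Omega)$. The Resampling Lemma gives
\[
\|\hat x+1_{S_i}a+1_{S_i}b\|=\|\hat x+1_{S_i}a+1_{S_i^c}b\| .
\]
Computing both sides in the Bochner space, we get
\[
\Phi(x+a+b)+\Phi(x)=\Phi(x+a)+\Phi(x+b).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hilbert}
If $X$ is additive and $p=2$, then $X$ is a Hilbert space.
\end{lemma}

\begin{proof}
Fix $x$, and let $q(h)=\Phi(x+h)+\Phi(x-h)-2\Phi(x)$. Then $q$ is
even, and $q(a+b)=q(a)+q(b)$ when $a\perp b$. Given $a$, choose
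$b\perp a$ with $\|b\|=\|a\|$. Then $a+b\perp a-b$, so
\[
q(2a)=q(a+b)+q(a-b)=2q(a)+2q(b).
\]
By symmetry $q(2a)=q(2b)$. The same argument applied to $a/2$ and
$b/2$ gives $q(a)=q(b)$. Hence $q(2a)=4q(a)$, and
$q(a)=\lim_k4^{-k}q(2^ka)=2\|a\|^2$. This is the parallelogram law.
\end{proof}

\subsection{Splitting a subspace of a Lebesgue space}

Call a seminorm $N$ on a finite-dimensional vector space $E$
\emph{admissible} if the normed space $E/\ker N$ belongs to
$\Age(X)$. In this subsection $X$ is additive, $p\ne2$, and
$Y=L_p(\Omega,\mu)$ is a subspace of $X$, where $\mu$ is a finite
measure. We prove the following.

\begin{proposition}\label{prop:split}
Let $E\subset Y$ be finite-dimensional, and suppose that
$\|e\|^p=N(e)^p+N'(e)^p$ on $E$, where $N$ and $N'$ are admissible.
Then there is a measurable $w:\Omega\to[0,1]$ such that
\[
N(e)^p=\int w\,|e|^p\,d\mu\qquad(e\in E).
\]
\end{proposition}

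Two lemmas are needed. The first compares two decompositions of a
single vector. For $t,s\in\R$ let $D(t,s)=|t+s|^p-|t|^p-|s|^p$.

\begin{lemma}\label{lem:cocycle}
Suppose that $f+f'=a+a'$, where $f\perp f'$ and $a\perp a'$. Then
there is $c$ with $0\le c\le\Phi(a)$ such that
\[
\Phi(tf+sa)-\Phi(tf)-\Phi(sa)=c\,D(t,s)\qquad(t,s\in\R).
\]
\end{lemma}

\begin{proof}
The left side is $g(t,s)=\Delta_{tf}\Delta_{sa}\Phi(0)$. By
additivity, the function $\Delta_{tf}\Delta_{sa}\Phi$ is invariant
under translation by multiples of $f'$ and of $a'$. Since
$f-a=a'-f'$, it takes the same value at $uf$ and at $ua$, for every
$u\in\R$. That is,
\begin{equation}\label{eq:cocycle}
g(t+u,s)-g(u,s)=g(t,u+s)-g(t,u).
\end{equation}
Define $\gamma:\Z\to\R$ by $\gamma(0)=0$ and
$\gamma(m+1)-\gamma(m)=g(m,1)$. Then
\begin{equation}\label{eq:coboundary}
g(m,n)=\gamma(m+n)-\gamma(m)-\gamma(n)\qquad(m,n\in\Z).
\end{equation}
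Indeed, both sides vanish at $n=0$, and by \eqref{eq:cocycle} with
$s=1$ they have the same increment from $n$ to $n+1$.

Since $g(-m,-n)=g(m,n)$, we may replace $\gamma$ by its even part.
There is only one even solution of \eqref{eq:coboundary}, because two
solutions differ by an additive function. For an integer $k\ge1$ we
have $g(km,kn)=k^pg(m,n)$, so $m\mapsto k^{-p}\gamma(km)$ is also an
even solution. Therefore $\gamma(m)=c|m|^p$ with $c=\gamma(1)$. Thus
$g=cD$ on $\Z^2$, and by homogeneity and continuity on $\R^2$.

It remains to bound $c$. The function $s\mapsto\Phi(f+sa)$ is convex,
and up to a constant it equals
\[
c\,|s+1|^p+(\Phi(a)-c)\,|s|^p .
\]
If $p>2$, its second derivatives at $0$ and $-1$ show that both
coefficients are nonnegative. If $p<2$, a negative coefficient would
destroy convexity near the singular point of its term, where the
other term is smooth.
\end{proof}

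\begin{lemma}\label{lem:density}
Let $e\in Y$, and suppose that $e=f+f'$ with $f,f'\in X$ and
$f\perp f'$. There is a measurable $w:\Omega\to[0,1]$ such that
\begin{equation}\label{eq:density}
\Delta_f\Delta_y\Phi(0)=\int w\,D(e,y)\,d\mu
\end{equation}
for every $y\in Y$ that vanishes where $e$ does. Moreover,
$\Phi(f)=\int w|e|^p\,d\mu$.
\end{lemma}

\begin{proof}
Let $G(y)=\Delta_f\Delta_y\Phi(0)$. By additivity,
$G(y+y')=G(y)+G(y')$ when $y,y'\in Y$ have disjoint supports. For a
measurable $A\subset\Omega$, apply Lemma~\ref{lem:cocycle} with
$a=1_Ae$ and $a'=1_{A^c}e$. This gives
\[
G(s1_Ae)=c(A)\,D(1,s),\qquad 0\le c(A)\le\int_A|e|^p\,d\mu .
\]
Since $c(A)=-G(-1_Ae)/2$, the set function $c$ is finitely additive.
The bound shows that it is countably additive and has the form
$c(A)=\int_Aw|e|^p\,d\mu$ with $0\le w\le1$. So \eqref{eq:density}
holds when $y$ is $e$ times a simple function. It follows in general
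because both sides are continuous in $y$.

For the last assertion take $y=-e$. The left side of
\eqref{eq:density} is $\Phi(f')-\Phi(f)-\Phi(e)=-2\Phi(f)$, and the
right side is $-2\int w|e|^p\,d\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $F=E/\ker N$ and $F'=E/\ker N'$. The diagonal map embeds $E$ in
$F\oplus_pF'$, which belongs to $\Age(X)$. By homogeneity we may
assume that $E\subset F\oplus_pF'\subset X$. Each $e\in E$ is then a
sum $f+f'$ with $f\in F$, $f'\in F'$ and $\|f\|=N(e)$. Let $w_e$ be
the function given by Lemma~\ref{lem:density}.

\begin{claim}
If $e_1,e_2\in E$, then $w_{e_1}=w_{e_2}$ almost everywhere on
$\{e_1e_2\ne0\}$.
\end{claim}

Write $e_i=f_i+f_i'$. Since $f_1\perp f_2'$ and $f_2\perp f_1'$,
additivity gives
\begin{equation}\label{eq:swap}
\Delta_{f_1}\Delta_{e_2}\Phi=\Delta_{f_1}\Delta_{f_2}\Phi
=\Delta_{f_2}\Delta_{e_1}\Phi .
\end{equation}
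Let $A\subset\{e_1e_2\ne0\}$ be measurable, let $t\in\R$, and put
$y=t1_A$. As $y\perp1_{A^c}e_2$, we have
$\Delta_y\Delta_{e_2}\Phi=\Delta_y\Delta_{1_Ae_2}\Phi$. Applying
\eqref{eq:density} to $1_Ae_2+y$, to $1_Ae_2$ and to $y$, we obtain
\[
\Delta_y\Delta_{f_1}\Delta_{e_2}\Phi(0)
=\int_Aw_{e_1}\,T(e_1,e_2,t)\,d\mu,
\]
where $T(r,s,t)=D(r,s+t)-D(r,s)-D(r,t)$. This is the third difference
of $|\cdot|^p$ at $0$ with steps $r,s,t$, so it is symmetric in its
arguments. Now \eqref{eq:swap} shows that the integral of
$(w_{e_1}-w_{e_2})\,T(e_1,e_2,t)$ over every such $A$ is zero. Hence,
at almost every point of $\{e_1e_2\ne0\}$, this product vanishes for
all rational $t$, and so for all $t$.

It suffices to check that $T(r,s,\cdot)$ is not identically zero when
$rs\ne0$. We have $T(r,s,t)=\psi(t)-\psi(0)$, where
\[
\psi(t)=|t+r+s|^p-|t+r|^p-|t+s|^p+|t|^p .
\]
If $p>2$, then $\psi$ is unbounded. If $p<2$, then $\psi$ tends to
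$0$ at infinity, whereas
$\psi(-(r+s)/2)=2^{1-p}(|r+s|^p-|r-s|^p)\ne0$. In neither case is
$\psi$ constant. This proves the claim.

As $E$ is finite-dimensional, some $e_0\in E$ has support containing
the support of every element of $E$, up to null sets. By the claim and
Lemma~\ref{lem:density}, $w=w_{e_0}$ is as required.
\end{proof}

\begin{corollary}\label{cor:even}
If $X$ is additive, then $p\notin\{4,6,8,\dots\}$.
\end{corollary}

\begin{proof}
Suppose that $p\ge4$ is even, and let $m=p/2+1$. For $\alpha\in\R$
and $j<m$, let $\theta^\alpha_j$ be the inner product on $\R^2$ with
the unit vector at angle $\alpha+j\pi/m$. The Fourier series of
$\cos^p$ involves only the frequencies $0,2,\dots,p$. Hence
$\sum_j|\theta^\alpha_j(e)|^p$ depends only on the Euclidean length
of $e$, and not on $\alpha$.

Embed $\R^2$ in $Y=\ell_p^m$ by $(\theta^0_j)_{j<m}$, and fix
$0<\alpha<\pi/m$. Apply Proposition~\ref{prop:split} with
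$N=|\theta^\alpha_0|$ and $N'^p=\sum_{j\ge1}|\theta^\alpha_j|^p$. It
gives $|\theta_0^\alpha|^p=\sum_jw_j|\theta^0_j|^p$ with $w_j\ge0$.
No $\theta^0_j$ vanishes on the line $\ker\theta^\alpha_0$, so every
$w_j$ is zero, which is absurd.
\end{proof}

\subsection{Averaging over rotations}

Proposition~\ref{prop:split} concerns only subspaces that already lie
in a Lebesgue space. The next lemma shows that this is enough. It
assumes only the standing hypothesis of the section.

\begin{lemma}\label{lem:average}
Suppose that $(\R^n,N)\in\Age(L_p)$ whenever $N$ and $N'$ are
admissible norms on $\R^n$ and $(N^p+N'^p)^{1/p}$ is Euclidean. Then
$\Age(X)=\Age(L_p)$.
\end{lemma}

\begin{proof}
Closure under $\oplus_p$ gives $\Age(L_p)\subset\Age(X)$. Conversely,
let $F=(\R^n,M)$ belong to $\Age(X)$. For a Borel set
$W\subset O(n)$ of positive Haar measure $|W|$, put
\[
M_W(x)=\Bigl(\int_WM(gx)^p\,dg\Bigr)^{1/p}.
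\]
This norm is admissible, since it is induced from $L_p(W;F)$. The
norm $M_{O(n)}$ is invariant under $O(n)$, so it is Euclidean. If $W$
is a small neighborhood of the identity, then
$M_{O(n)}^p=M_W^p+M_{W^c}^p$, and hence $(\R^n,M_W)\in\Age(L_p)$. As
$W$ shrinks, $|W|^{-1/p}M_W$ converges to $M$. Since $\Age(L_p)$ is
closed, it contains $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:sums} there is $p<\infty$ such that $\Age(X)$
is closed under $\oplus_p$. By Proposition~\ref{prop:additive}, $X$
is additive. If $p=2$ we are done by Lemma~\ref{lem:hilbert}.

Let $p\ne2$. Every Euclidean space embeds in $L_p$, and $L_p$ embeds
in $X$. So Proposition~\ref{prop:split} verifies the hypothesis of
Lemma~\ref{lem:average}, and $\Age(X)=\Age(L_p)$.
Corollary~\ref{cor:even} excludes $p=4,6,8,\dots$.

By homogeneity, each finite-dimensional subspace of $X$ lies in a
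copy of $L_p$ inside $X$. Hence, for every $\eps>0$, it lies in a
subspace that is $(1+\eps)$-isomorphic to some $\ell_p^n$. By the
theorem of Lindenstrauss, Pe{\l}czy\'nski and Tzafriri, a Banach space
with this property is isometric to some $L_p(\mu)$; see
\cite[\S17]{La}.
\end{proof}

\section{Stability}
\label{sec:stable}

A Banach space is \emph{stable} in the sense of Krivine and Maurey
if
\[
\lim_m\lim_n\|x_m+y_n\|=\lim_n\lim_m\|x_m+y_n\|
\]
for all bounded sequences for which both sides exist. The spaces
$L_p(\mu)$, $1\le p<\infty$, are stable \cite{KM}.

\begin{theorem}\label{thm:equiv}
For a homogeneous Banach space $X$ the following are equivalent.
\begin{enumerate}[\rm(1)]
\item $X$ is simple.
\item $X$ is stable.
\item $X$ is isometric to some $L_p(\mu)$, where $1\le p<\infty$ and
$p\ne4,6,8,\dots$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{thm:main} says that (1) implies (3), and (3) implies (2)
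by \cite{KM}. That (2) implies (1) is standard. By compactness, the
balls of $X$ form a universal domain of a Hausdorff compact abstract
theory. Types are determined by the formulas $\|x+y\|$, and (2) says
that these formulas are stable. So the theory is stable (see
\cite{BU}). In a stable Hausdorff compact abstract theory, dividing
has finite and local character and all types have free extensions
\cite{BY1,BY2}.
\end{proof}

\begin{corollary}
Let $Z$ be an infinite-dimensional Banach space whose continuous
first-order theory is simple and eliminates quantifiers. Then $Z$ is
elementarily equivalent to $L_p$ for some
$p\in[1,\infty)\setminus\{4,6,8,\dots\}$.
\end{corollary}

\begin{proof}
A monster model of the theory is a simple homogeneous Banach space,
so it has the age of such an $L_p$. The theory of $L_p$ also
eliminates quantifiers \cite[\S13]{HI}. The two theories are
therefore model completions of the same universal theory, and they
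coincide.
\end{proof}

We now pass to separable spaces. An infinite-dimensional Banach space
$Z$ is \emph{Fra\"{\i}ss\'e} if for all $n$ and $\eps>0$ there is
$\delta>0$ with the following property. Whenever $E\subset Z$ has
dimension $n$ and a linear map $\varphi:E\to Z$ satisfies
$(1+\delta)^{-1}\|e\|\le\|\varphi e\|\le(1+\delta)\|e\|$, there is an
automorphism $g$ of $Z$ with $\|g|_E-\varphi\|\le\eps$. We need these
results from \cite[\S\S2 and 4]{FLMT}.
\begin{itemize}
\item The age of a Fra\"{\i}ss\'e space $Z$ is closed and has the
amalgamation property, and every separable space with age contained
in $\Age(Z)$ embeds in $Z$.
\item Separable Fra\"{\i}ss\'e spaces with the same age are
isometric.
\item $L_p$ is Fra\"{\i}ss\'e for
$p\in[1,\infty)\setminus\{4,6,8,\dots\}$.
\end{itemize}

\begin{corollary}\label{cor:fraisse}
Up to isometry, the stable separable Fra\"{\i}ss\'e Banach spaces are
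exactly the spaces $L_p[0,1]$ with $1\le p<\infty$ and
$p\ne4,6,8,\dots$.
\end{corollary}

\begin{proof}
These spaces are stable and Fra\"{\i}ss\'e. Conversely, let $Z$ be
stable, separable and Fra\"{\i}ss\'e. By Remark~\ref{rem:homog}(i)
there is a homogeneous $X$ with the age of $Z$. Every separable
subspace of $X$ embeds in $Z$, so $X$ is stable. By
Theorems~\ref{thm:equiv} and~\ref{thm:main}, $\Age(Z)=\Age(L_p)$ for
one of the listed exponents. Hence $Z$ is isometric to $L_p$.
\end{proof}

\section{Reflexive spaces}
\label{sec:reflexive}

Simplicity was used for two purposes, to produce $\ell_p$-sums and to
prove additivity. We show here that a fixed point property can serve
the first purpose and that reflexivity can replace the second.

A norm $\nu$ on $\R^2$ is \emph{absolute} if
$\nu(s,t)=\nu(|s|,|t|)$ and $\nu(1,0)=\nu(0,1)=1$. The space
$E\oplus_\nu F$ is $E\times F$ with the norm $\nu(\|e\|,\|f\|)$.

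\begin{theorem}\label{thm:reflexive}
Let $X$ be a reflexive homogeneous Banach space whose age is closed
under $\oplus_\nu$ for some absolute norm $\nu$. Then
$\Age(X)=\Age(L_p)$ for some $p\in(1,\infty)\setminus\{4,6,8,\dots\}$.
\end{theorem}

Fix $X$ and $\nu$ as in the theorem. The unit sphere of a reflexive
space contains an extreme point of the ball and a point of Fr\'echet
differentiability of the norm. Since automorphisms act transitively
on the sphere, $X$ is strictly convex and Fr\'echet smooth.

\begin{lemma}
$\Age(X)$ is closed under $\oplus_p$ for some $p\in(1,\infty)$.
\end{lemma}

\begin{proof}
Let $\nu_1(t_1)=|t_1|$ and
$\nu_{n+1}(t_1,\dots,t_{n+1})=\nu(\nu_n(t_1,\dots,t_n),t_{n+1})$.
Together these define a norm on the finitely supported sequences, and
$\Age(X)$ is closed under $\nu_n$-sums. Let $p$ be given by Krivine's
theorem for the coordinate vectors. For each $\eps>0$ there are
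disjointly supported $u,v\in\R^n$, for some $n$, that are
$(1+\eps)$-equivalent to the basis of $\ell_p^2$. For
$E,F\in\Age(X)$, the map $(e,f)\mapsto(u_ie+v_if)_{i\le n}$ takes
values in a $\nu_n$-sum of copies of $E$ and $F$. It induces the norm
$\nu_n(\|e\|u+\|f\|v)$. Letting $\eps$ tend to $0$ gives
$E\oplus_pF\in\Age(X)$. Strict convexity excludes $p=1$ and
$p=\infty$.
\end{proof}

With this $p$ we use the notation of Section~\ref{sec:lebesgue}. For
a finite-dimensional subspace or finite set $E$, let $\dcl(E)$ be the
closed subspace of vectors fixed by every automorphism that fixes $E$
pointwise. It is small, since its elements have distinct types over
$E$.

\begin{lemma}\label{lem:dcl}
\leavevmode
\begin{enumerate}[\rm(i)]
\item If finite-dimensional $E,F\subset X$ form an $\ell_p$-sum, then
so do $\dcl(E)$ and $\dcl(F)$.
\item If $a,b$ are partners, then $\dcl(a,b)=\dcl(a)+\dcl(b)$.
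\end{enumerate}
\end{lemma}

\begin{proof}
(i) Embed the external sum $\dcl(E)\oplus_p\dcl(F)$ in $X$ over
$E+F$. The restriction of the embedding to $\dcl(E)$ extends to an
automorphism fixing $E$, so it is the identity. The same holds for
$\dcl(F)$.

(ii) Let $z\in\dcl(a,b)$. For partners $a',b'$, let $z(a',b')$ be the
unique $z'$ with $\tp(a'b'z')=\tp(abz)$. Suppose that
$a_1,a_2,b_1,b_2$ is the standard basis of a copy of $\ell_p^4$. By
(i), the triples $(a_i,b_i,z(a_i,b_i))$ for $i=1,2$ span subspaces
forming an $\ell_p$-sum. So $2^{-1/p}$ times the sum of these triples
has the type of $abz$. The same is true after interchanging $b_1$ and
$b_2$, and this does not change the first two entries of the sum.
Therefore
\begin{equation}\label{eq:match}
z(a_1,b_1)+z(a_2,b_2)=z(a_1,b_2)+z(a_2,b_1).
\end{equation}

Suppose that $z(\cdot,\cdot)$ is odd in its first variable. Replace
$a_2$ by $-a_2$ in \eqref{eq:match} and add the two equations. This
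gives $z(a_1,b_1)=z(a_1,b_2)$. Given another partner $b'$ of $a$,
choose partners $a'',b''$ whose span forms an $\ell_p$-sum with the
span of $a,b,b'$. Then $z(a,b)=z(a,b'')=z(a,b')$. Hence
$z\in\dcl(a)$. Similarly, $z\in\dcl(b)$ if $z(\cdot,\cdot)$ is odd in
its second variable.

In general $z(-a,b)=-z(a,-b)$, because $x\mapsto-x$ is an
automorphism. So
\[
2z=\bigl(z(a,b)-z(-a,b)\bigr)+\bigl(z(a,b)-z(a,-b)\bigr),
\]
and the two terms are of the two kinds just treated.
\end{proof}

Let $J:X\to X^*$ be the derivative of $\Phi/p$. It is a continuous
bijection, with $\langle Jx,x\rangle=\Phi(x)$ and
$J(tx)=|t|^{p-1}\operatorname{sgn}(t)Jx$. Define a second addition on
$X$ by
\[
x\boxplus y=J^{-1}(Jx+Jy).
\]
Automorphisms preserve $\boxplus$, so each $\dcl(E)$ is closed under
it.

\begin{lemma}\label{lem:boxplus}
If $a\perp b$, then $a\boxplus b=a+b$.
\end{lemma}

\begin{proof}
We may assume that $a,b\ne0$. By Lemma~\ref{lem:dcl},
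$z=a\boxplus b$ lies in $W=\dcl(a)\oplus_p\dcl(b)$. Differentiating
the norm of this sum shows that $J(a+b)$ and $Ja+Jb=Jz$ agree on $W$.
Since $\Phi$ is strictly convex on $W$, it follows that $z=a+b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reflexive}]
We verify the hypothesis of Lemma~\ref{lem:average}. Let $N,N'$ be as
there, and let $F=(\R^n,N)$ and $F'=(\R^n,N')$. The diagonal $E$ of
$F\oplus_pF'$ is Euclidean. So we may assume that
$F\oplus_pF'\subset X$ and that $E$ lies in a copy $Y\subset X$ of
$L_p$. Let $V=\dcl(F)\oplus_p\dcl(F')$, and let $P$ be the projection
of $V$ onto its first summand. Thus $P(E)=F$. By
Lemma~\ref{lem:boxplus}, $V$ is closed under $\boxplus$ and this
operation is computed in each summand separately. So $P$ preserves
$\boxplus$.

The same lemma shows that on simple functions in $Y$, the operation
$\boxplus$ agrees with the pointwise operation defined by the duality
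map $J_Y$ of $L_p$. By continuity this holds on all of $Y$. If $p=2$,
then $\boxplus$ and $+$ agree on $E$, and hence on $F$. So $J$ is
linear on $F$, and $F$ is Euclidean.

Let $p\ne2$. The closed subspace $W=Y\cap V$ contains $E$ and is
closed under $\boxplus$. Hence $J_Y(W)$ is a linear subspace of
$Y^*$, and restriction maps it isometrically onto $W^*$. The adjoint
of the inverse of this restriction is a contractive projection of $Y$
onto $W$. By And\^o's theorem \cite{An}, the range of a contractive
projection on $L_p$ is isometric to some $L_p(\mu)$. So a basis of
$E$ can be approximated arbitrarily well from copies of spaces
$\ell_p^m$ in $W$.

Let $y_1,\dots,y_m$ be the standard basis of such a copy, and put
$u_i=Py_i$. By Lemma~\ref{lem:boxplus},
$\sum t_iy_i=t_1y_1\boxplus\dots\boxplus t_my_m$. Applying $P$ gives
\[
J\Bigl(\sum t_iu_i\Bigr)=\sum J(t_iu_i).
\]
For $i\ne j$, equality of the mixed partial derivatives of
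$\Phi(su_i+tu_j)$ now reads
\[
s^{p-2}\langle Ju_i,u_j\rangle=t^{p-2}\langle Ju_j,u_i\rangle
\qquad(s,t>0).
\]
As $p\ne2$, both pairings vanish. Hence
$\Phi(\sum t_iu_i)=\sum|t_i|^p\Phi(u_i)$. It follows that $F=P(E)$ is
a limit of subspaces of spaces $\ell_p^m$, so $F\in\Age(L_p)$.

By Lemma~\ref{lem:average}, $\Age(X)=\Age(L_p)$. For $p\ne2$, vectors
$a\perp b$ in $L_p$ have disjoint supports. Hence $X$ is additive,
and Corollary~\ref{cor:even} excludes $p=4,6,8,\dots$.
\end{proof}

A topological group is \emph{extremely amenable} if each of its
continuous actions on a nonempty compact space has a fixed point.
With the strong operator topology, the isometry groups of $L_p$ and
of the Gurarij space have this property. For a Fra\"{\i}ss\'e space it
is equivalent to an approximate Ramsey property of the age
\cite[\S5]{FLMT}.

\begin{corollary}\label{cor:ramsey}
A separable reflexive Fra\"{\i}ss\'e space with extremely amenable
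isometry group is isometric to $L_p[0,1]$ for some
$p\in(1,\infty)\setminus\{4,6,8,\dots\}$.
\end{corollary}

\begin{proof}
Let $Z$ be the space and $G$ its isometry group, and let $X$ be
homogeneous with the age of $Z$. The orbits of $G$ on the unit sphere
are dense, and a reflexive space with this property is uniformly
convex (see \cite{CFR}). So $X$ is uniformly convex, hence reflexive.

Consider the seminorms on $Z\times Z$ that induce the given norm on
each factor and are admissible on each finite-dimensional subspace.
One example is $(x,y)\mapsto\|x+y\|$. Since $\Age(X)$ is closed, they
form a compact set in the topology of pointwise convergence. They are
uniformly Lipschitz, so the extremely amenable group $G\times G$ acts
continuously on this set. By density of the orbits, a fixed point has
the form $\nu(\|x\|,\|y\|)$ for an absolute norm $\nu$. Thus
$\Age(X)$ is closed under $\oplus_\nu$. By
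Theorem~\ref{thm:reflexive}, $Z$ has the age of one of the listed
spaces, and so is isometric to it.
\end{proof}

\section{Examples}

The examples below show that every exponent in
Theorem~\ref{thm:main} occurs and that neither simplicity nor
homogeneity can be dropped.

\subsection{Lebesgue spaces}

For $p\in[1,\infty)\setminus\{4,6,8,\dots\}$ the space $L_p$ is
Fra\"{\i}ss\'e and stable, so $\Age(L_p)$ is the age of a simple
homogeneous space. For $p=2$ this is the example of
\cite[Theorem 6.3]{BL}. Dividing in the Banach lattices $L_p(\mu)$ is
described in \cite{BBH}.

Buechler and Lessmann showed that every Hilbert space is a subspace
of a simple homogeneous one. By Theorem~\ref{thm:main}, a Banach space
is a subspace of some simple homogeneous Banach space if and only if
it embeds in an $L_p(\mu)$ with $p<\infty$ and $p\ne4,6,8,\dots$. For
instance $\ell_4$, although stable, has no such extension.

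\subsection{The Gurarij space}

The class of all finite-dimensional spaces is closed and has the
amalgamation property. It is the age of the Gurarij space. The
corresponding homogeneous space is not simple, by
Lemma~\ref{lem:noinfty}. Its age is closed under every $\oplus_\nu$,
so reflexivity cannot be omitted from Theorem~\ref{thm:reflexive} or
from Corollary~\ref{cor:ramsey}.

\subsection{Mixed norms}

The space $L_3([0,1];L_1)$ is stable \cite{KM}, and its isometry
group has dense orbits on the unit sphere \cite{GJK}. It contains
both $\ell_1$ and $\ell_3$, so it embeds in no $L_p$ with $p<\infty$.
Thus Corollary~\ref{cor:fraisse} fails if the Fra\"{\i}ss\'e property
is required only in dimension one.

\begin{thebibliography}{FLMT20}

\bibitem[And66]{An} T.~And\^o, \emph{Contractive projections in $L_p$
spaces}, Pacific J. Math. \textbf{17} (1966), 391--405.

\bibitem[BY03a]{BY1} I.~Ben Yaacov, \emph{Simplicity in compact
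abstract theories}, J. Math. Log. \textbf{3} (2003), 163--191.

\bibitem[BY03b]{BY2} I.~Ben Yaacov, \emph{Thickness, and a categoric
view of type-space functors}, Fund. Math. \textbf{179} (2003),
199--224.

\bibitem[BY13]{BY3} I.~Ben Yaacov, \emph{On theories of random
variables}, Israel J. Math. \textbf{194} (2013), 957--1012.

\bibitem[BBH11]{BBH} I.~Ben Yaacov, A.~Berenstein and C.~W. Henson,
\emph{Model-theoretic independence in the Banach lattices
$L_p(\mu)$}, Israel J. Math. \textbf{183} (2011), 285--320.

\bibitem[BU10]{BU} I.~Ben Yaacov and A.~Usvyatsov, \emph{Continuous
first order logic and local stability}, Trans. Amer. Math. Soc.
\textbf{362} (2010), 5213--5259.

\bibitem[BHV18]{BHV} A.~Berenstein, T.~Hyttinen and A.~Villaveces,
\emph{Hilbert spaces with generic predicates}, Rev. Colombiana Mat.
\textbf{52} (2018), 107--130.

\bibitem[Boh40]{Bo} F.~Bohnenblust, \emph{An axiomatic
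characterization of $L_p$-spaces}, Duke Math. J. \textbf{6} (1940),
627--640.

\bibitem[BL03]{BL} S.~Buechler and O.~Lessmann, \emph{Simple
homogeneous models}, J. Amer. Math. Soc. \textbf{16} (2003), 91--121.

\bibitem[CFR22]{CFR} F.~Cabello S\'anchez, V.~Ferenczi and
B.~Randrianantoanina, \emph{On Mazur rotations problem and its
multidimensional versions}, S\~ao Paulo J. Math. Sci. \textbf{16}
(2022), 406--458.

\bibitem[CHL85]{CHL} G.~Cherlin, L.~Harrington and A.~H. Lachlan,
\emph{$\aleph_0$-categorical, $\aleph_0$-stable structures}, Ann.
Pure Appl. Logic \textbf{28} (1985), 103--135.

\bibitem[FL24]{FL} V.~Ferenczi and J.~Lopez-Abad, \emph{Envelopes in
Banach spaces}, Banach J. Math. Anal. \textbf{18} (2024).

\bibitem[FLMT20]{FLMT} V.~Ferenczi, J.~Lopez-Abad, B.~Mbombo and
S.~Todorcevic, \emph{Amalgamation and Ramsey properties of $L_p$
spaces}, Adv. Math. \textbf{369} (2020), 107190.

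\bibitem[GJK94]{GJK} P.~Greim, J.~E. Jamison and A.~Kami\'nska,
\emph{Almost transitivity of some function spaces}, Math. Proc.
Cambridge Philos. Soc. \textbf{116} (1994), 475--488.

\bibitem[HI02]{HI} C.~W. Henson and J.~Iovino, \emph{Ultraproducts in
analysis}, in: Analysis and Logic, London Math. Soc. Lecture Note
Ser. 262, Cambridge Univ. Press, 2002, 1--110.

\bibitem[Kri76]{Kr} J.-L. Krivine, \emph{Sous-espaces de dimension
finie des espaces de Banach r\'eticul\'es}, Ann. of Math. (2)
\textbf{104} (1976), 1--29.

\bibitem[KM81]{KM} J.-L. Krivine and B.~Maurey, \emph{Espaces de
Banach stables}, Israel J. Math. \textbf{39} (1981), 273--295.

\bibitem[Lac74]{La} H.~E. Lacey, \emph{The Isometric Theory of
Classical Banach Spaces}, Springer, 1974.

\bibitem[Lus78]{Lu} W.~Lusky, \emph{Some consequences of W. Rudin's
paper ``$L_p$-isometries and equimeasurability''}, Indiana Univ.
Math. J. \textbf{27} (1978), 859--866.

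\bibitem[Ran99]{Ra} B.~Randrianantoanina, \emph{On isometric
stability of complemented subspaces of $L_p$}, Israel J. Math.
\textbf{113} (1999), 45--60.

\bibitem[SU19]{SU} S.~Shelah and A.~Usvyatsov, \emph{Minimal stable
types in Banach spaces}, Adv. Math. \textbf{355} (2019), 106738.

\bibitem[Zip66]{Zi} M.~Zippin, \emph{On perfectly homogeneous bases
in Banach spaces}, Israel J. Math. \textbf{4} (1966), 265--272.

\end{thebibliography}

\end{document}
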